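# Optimal rigidity of the extreme eigenvalues of random lifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the extreme new eigenvalues of a uniformly random $n$-lift of a fixed finite graph. The base may be any connected multigraph with more edges than vertices, carrying arbitrary nonzero edge weights and an arbitrary potential. We prove that each of the first few new eigenvalues lies within $n^{-2/3+\varepsilon}$ of the spectral edge of the universal cover. The exponent $2/3$ cannot be improved in general. We also obtain a local law outside the spectrum down to the same scale. The proof regards the short cycles of the lift as a finite-rank spike and shows, through quadratic forms of the Green function, that this spike is subcritical. The Green function is controlled by an approximate inverse built from self-avoiding paths.

## 1. Introduction

Random lifts are a basic source of sparse graphs with a prescribed local structure. Every lift inherits the eigenvalues of its base, and its expansion is governed by the remaining, *new* eigenvalues. Friedman [11] conjectured that these are asymptotically bounded by the spectral radius of the universal cover, and Bordenave and Collins [5] proved it. Random matrix theory predicts that the error is of order $n^{-2/3}$. In this paper we establish this exponent for a general base.

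Let $(V,E)$ be a finite multigraph, with loops allowed. Each edge gives two oriented edges $e\ne\bar e$, which we call *letters*. We write $\vec E$ for the set of letters and $o(e),t(e)$ for the origin and terminus of $e$. We consider the symmetric matrix

$$
A=\sum_{v\in V}b_v\,E_{vv}\otimes I_n+\sum_{e\in\vec E}a_e\,E_{o(e)t(e)}\otimes S_e , \tag{1.1}
$$

where the $E_{uv}$ are matrix units. It is indexed by $V\times\{1,\dots,n\}$, and the set $\{v\}\times\{1,\dots,n\}$ is the *fibre* over $v$.

**Assumption 1.1.** The following hold throughout.

(i) *(On the base.)* The multigraph $(V,E)$ is fixed and connected, and $|E|>|V|$.

(ii) *(On the coefficients.)* The numbers $b_v$ and $a_e=a_{\bar e}\neq0$ are real and fixed.

(iii) *(On the lift.)* The $S_e$ are uniform $n\times n$ permutation matrices, independent apart from the relations $S_{\bar e}=S_e^{\top}$.

For $a\equiv1$ and $b\equiv0$, $A$ is the adjacency matrix of the random lift. Let $\Pi$ be the orthogonal projection onto the vectors with zero sum on every fibre. It commutes with $A$. The new eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ are the eigenvalues of $A$ on $\operatorname{Ran}\Pi$. Let $A_{\mathbb T}$ be the operator with the same coefficients on the universal cover $\mathbb T$, and set $\rho=\max\operatorname{spec}A_{\mathbb T}$.

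### 1.1. Summary of previous related results

For adjacency matrices, the lower bound $\lambda_1\ge\rho-o(1)$ is Greenberg's extension [14] of the Alon–Boppana theorem. Upper bounds were developed in [11, 21, 24]. The bound $\rho+o(1)$ was proved for regular graphs by Friedman [12], for regular bases in [13, 4], and in general in [5].

Much less is known about the rate. The polynomial method of Chen, Garza-Vargas, Tropp and van Handel [8] gives an upper bound with error $n^{-1/8}$, up to logarithms, for all polynomials in random permutations. See [9] for refinements of the method and [26] for a recent extension to block models.

For uniform random regular graphs, Huang and Yau [19] obtained a power saving. Huang, McKenzie and Yau then proved rigidity at the scale $n^{-2/3+\varepsilon}$ [17] and the Tracy–Widom law [18]. These works use local resampling and the self-consistent equation of the regular tree. To our knowledge, the exponent $2/3$ has not been obtained for lifts of a general base.

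### 1.2. An overview of our results

We show that $|\lambda_k-\rho|\le n^{-2/3+\varepsilon}$ for every fixed $k$. The base need not be regular, and it may have loops, multiple edges and leaves. We also estimate the trace of the Green function up to distance $n^{-2/3+\varepsilon}$ from the edge. As applications, we bound the new spectral radius and locate the phase transition for a spike placed at one vertex.

**Notation.** An event holds *with high probability* (w.h.p.) if its probability tends to one. The constants $c,C>0$ depend only on the base and the coefficients unless indicated otherwise, and $x\asymp y$ means $cy\le x\le Cy$. We write $e\to f$ if $t(e)=o(f)$ and $f\ne\bar e$. A *word* is a sequence $e_1\to\dots\to e_m$. We fix $L=1+\max_v(|b_v|+\sum_{o(e)=v}|a_e|)$, which bounds both $\|A\|+1$ and $\|A_{\mathbb T}\|+1$.

**Organization.** Section 2 states the results and explains the strategy, and Section 3 gives the applications. Section 4 contains preliminaries, and Section 5 the Green function representations. Section 6 derives the theorems from one technical estimate, Proposition 6.1, which is proved in Appendix A.

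## 2. Main results, proof strategy and novelties

### 2.1. Main results

**Theorem 2.1.** *Under Assumption 1.1, for every fixed $k\ge1$ and $\varepsilon>0$, w.h.p.*

$$|\lambda_k-\rho|\le n^{-2/3+\varepsilon}.$$

Replacing $(a,b)$ by $(-a,-b)$ gives the same statement for the smallest new eigenvalues and $\min\operatorname{spec}A_{\mathbb T}$.

For $\lambda>\rho$, let $G_v(\lambda)$ be the diagonal entry of $(\lambda-A_{\mathbb T})^{-1}$ at a vertex over $v$. Set

$$g(\lambda)=\sum_{v\in V}G_v(\lambda),\qquad \mathcal G(\lambda)=\big((\lambda-A)|_{\operatorname{Ran}\Pi}\big)^{-1}\Pi .$$

**Theorem 2.2.** *Under Assumption 1.1, fix $\varepsilon,\eta>0$. For every deterministic $\lambda=\lambda(n)\in[\rho+n^{-2/3+\varepsilon},\rho+1]$, w.h.p.*

$$
\big|\operatorname{Tr}\mathcal G(\lambda)-n\,g(\lambda)\big|\le \frac{n^{\eta}}{\lambda-\rho}. \tag{2.1}
$$

**Remark 2.3.** The exponent in Theorem 2.1 is sharp. Take one vertex with $d\ge2$ loops, $a\equiv1$ and $b=0$. The lift is simple with probability bounded away from zero. Conditionally on this event, it is contiguous to the uniform $2d$-regular graph [15], whose second eigenvalue fluctuates on the scale $n^{-2/3}$ [18].

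**Remark 2.4.** Assumption 1.1(i) excludes, among connected graphs, only trees and unicyclic graphs. We do not identify the limiting law of $n^{2/3}(\lambda_1-\rho)$, and we do not treat the interior gaps of the spectrum.

### 2.2. Proof strategy and novelties

Our treatment of short cycles shares an idea with the study of spiked covariance matrices by Bao, Ding, Wang and Wang [2], which builds on [20, 3]. There a finite-rank spike is removed by the matrix inversion lemma. The outlying eigenvalues are then read off from a few quadratic forms of the unspiked Green function, at spectral parameters as close as $n^{-2/3+\varepsilon}$ to the edge.

We apply this idea to a matrix with no visible spike. The lift is coupled to a lift without short cycles, and the two differ by a matrix of bounded rank. The resulting secular matrix converges to an explicit positive definite matrix, so the short cycles create no outlier.

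In [2] the Green function is controlled by an existing isotropic local law. We have no such input here, and producing a substitute is the main new step. Following [5], we pass to a non-backtracking operator $B$ whose weights come from $\mathbb T$. The sum $Y$ over centred self-avoiding paths satisfies $(I-B)Y\approx I-R$, where $R$ is a sum over walks with exactly one self-intersection. We show that $R^p$ is negligible for $p=\lfloor c\log n\rfloor$.

The walks that occur have length up to about $n^{1/3}$, but they consist of only $O(\log n)$ almost self-avoiding pieces. Each piece has at most $C^{\chi+2}$ routes through a graph of excess $\chi$. This is why dense subgraphs, the usual obstacle for the trace method, do no harm.

Several ingredients are borrowed. Self-avoiding paths were used for sparse graphs in [22, 16]. Expanding at the first self-intersection is the opening step of the lace expansion [7]. Counting walks by their skeleton follows [10], and the centring of non-backtracking walks follows [6, 4].

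## 3. Applications

Since $\mathbb T$ is bipartite, the spectrum of its adjacency operator is symmetric. Theorem 2.1 and the sentence after it therefore give the following.

**Corollary 3.1.** *If $a\equiv1$ and $b\equiv0$, then for every $\varepsilon>0$, w.h.p. $\big|\max_i|\lambda_i|-\rho\big|\le n^{-2/3+\varepsilon}$.*

We will see that $G_v(\rho):=\lim_{\lambda\downarrow\rho}G_v(\lambda)$ is finite. It determines the critical strength of a local spike.

**Corollary 3.2.** *Fix $d>0$ and a vertex $x$ over $v$. Let $\mu$ be the largest eigenvalue of $\Pi(A+dE_{xx})\Pi$ on $\operatorname{Ran}\Pi$. If $dG_v(\rho)<1$, then for every $\varepsilon>0$, w.h.p. $|\mu-\rho|\le n^{-2/3+\varepsilon}$. If $dG_v(\rho)>1$, then $\mu$ converges in probability to the solution $\lambda>\rho$ of $dG_v(\lambda)=1$.*

The proof is given at the end of Section 6.

## 4. Preliminaries

### 4.1. The Green function of the universal cover

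Cut an edge of $\mathbb T$ lying over $e$, and keep the branch containing its terminal vertex. For $\lambda>\rho$, let $\zeta_e(\lambda)$ be the diagonal resolvent entry of this branch at that vertex. It is positive and decreasing in $\lambda$. The Schur complement formula gives

$$
\frac1{\zeta_e}=\lambda-b_{t(e)}-\sum_{f:\,e\to f}a_f^2\zeta_f,\qquad 
\frac1{G_v}=\lambda-b_v-\sum_{o(e)=v}a_e^2\zeta_e . \tag{4.1}
$$

Put $w_e=w_{\bar e}=a_e\sqrt{\zeta_e\zeta_{\bar e}}$. Then (4.1) yields

$$
(1-w_e^2)\,G_{o(e)}=\zeta_{\bar e}. \tag{4.2}
$$

The square-root behaviour in the next lemma is classical for trees with finitely many cone types [23]. We prove the form that we need.

**Lemma 4.1.** *The functions $\zeta_e,w_e,G_v$ extend continuously to $[\rho,L]$, and $G_v\asymp1$ there. There are $c_0,\tau>0$ such that, with $\delta=c_0\sqrt{\lambda-\rho}\le 1/2$, for all $\lambda\in[\rho,L]$ and $m\ge1$,*

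$$
|w_e|\le(1-\tau)(1-\delta),\qquad \sum_{e_1\to\dots\to e_m}w_{e_1}^2\cdots w_{e_m}^2\le C(1-\delta)^{2m}. \tag{4.3}
$$

*Moreover, $-g'(\lambda)\asymp(\lambda-\rho)^{-1/2}$ on $(\rho,L]$.*

*Proof.* By (4.2), $a_e^2\zeta_e\zeta_{\bar e}<1$. By (4.1), $\zeta_e\ge(\lambda-b_{t(e)})^{-1}\ge c$. Hence $\zeta_e\asymp1$, and by monotonicity $\zeta_e$ and $w_e$ extend continuously to $\rho$. Define

$$N_{ef}=\zeta_e^2a_f^2\mathbf 1(e\to f),\qquad F_{ef}=w_f^2\mathbf 1(e\to f).$$

By (4.2), $N=DFD^{-1}$ with $D=\operatorname{diag}(\zeta_e^2/G_{t(e)})$. Let $r(\lambda)$ be their common spectral radius. Differentiating (4.1) shows that the positive vector $u=(-\zeta_e')_e$ satisfies

$$u=(\zeta_e^2)_e+Nu. \tag{4.4}$$

Thus $r<1$ for $\lambda>\rho$.

Let the *core* be what remains of the base after leaves are deleted repeatedly. It is connected, has minimum degree at least two, and is not a cycle. So the matrix $\mathbf 1(e\to f)$ on its letters is irreducible and has spectral radius greater than one. A word has at most $2|V|$ letters outside the core, all at its beginning or end. Hence $r$ is the Perron root of the core block of $F$, whose nonzero entries are $\asymp1$. By the Perron–Frobenius theorem, uniformly on $[\rho,L]$,

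$$(F^m\mathbf 1)_e\le Cr^m\ \text{ for all }e,\qquad (F^m\mathbf 1)_e\ge cr^m\ \text{ for $e$ in the core}. \tag{4.5}$$

Suppose that $|w_e(\rho)|=1$ for some $e$. By (4.2) and connectedness, all $G_v$ then diverge at $\rho$ and all $|w_f(\rho)|$ equal one. This gives $r(\rho)>1$, a contradiction. So $\max_e|w_e(\rho)|<1$, and $G_v\asymp1$ by (4.2).

Next, $r(\rho)=1$. Otherwise $I-N$, which is the Jacobian of the fixed point equations for $\zeta$, would be invertible at $\rho$. The implicit function theorem would continue every $G_v$ analytically across $\rho$, with real values on the real line. By Stieltjes inversion, no spectral measure of $A_{\mathbb T}$ at a vertex would charge a neighbourhood of $\rho$. This contradicts $\rho\in\operatorname{spec}A_{\mathbb T}$.

By (4.4) and (4.5), $u_e\le C/(1-r)$ for all $e$, and $u_e\asymp1/(1-r)$ on the core. First-order perturbation of the Perron root gives

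$$-r'/r=\sum_{e\in\text{core}}\pi_e\Big(\frac{u_e}{\zeta_e}+\frac{u_{\bar e}}{\zeta_{\bar e}}\Big),$$

where $\pi_e\asymp1$ is the normalized product of the left and right Perron vectors. Hence $-r'\asymp1/(1-r)$, and integration gives $1-r\asymp\sqrt{\lambda-\rho}$. This proves (4.3) for small $c_0$ and $\tau$. Finally, $-G_v'=G_v^2(1+\sum_{o(e)=v}a_e^2u_e)$, so $-g'\asymp1/(1-r)$. ∎

### 4.2. An auxiliary lemma

A *cell* is a possible edge of the lift. Formally, it is a triple $(e,x,y)$ with $x$ over $o(e)$ and $y$ over $t(e)$, identified with $(\bar e,y,x)$. Its end at $x$ carries the letter $e$, and its end at $y$ carries $\bar e$. For a cell $\mathsf c$, let $S_{\mathsf c}$ be the corresponding entry of $S_e$, and put $\xi_{\mathsf c}=S_{\mathsf c}-1/n$.

Two distinct cells *conflict* if they have ends with the same letter at the same vertex. This means that they share a row or a column of one permutation matrix. The next lemma is a version of an estimate of Bordenave [4].

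**Lemma 4.2.** *Consider $k\le n^{1/3}$ distinct cells with multiplicities $m_{\mathsf c}\ge1$. Let $N_2$ be the number of them that conflict with another one. Let $N_1$ be the number of the others that have multiplicity one. Then*

$$\Big|\mathbb E\prod_{\mathsf c}\xi_{\mathsf c}^{m_{\mathsf c}}\Big|\le C\,2^{N_2}\,n^{-k-N_1/6}.$$

*Proof.* By independence it suffices to treat one permutation. Write $\xi_{\mathsf c}^{m_{\mathsf c}}=\alpha_{\mathsf c}S_{\mathsf c}+\beta_{\mathsf c}$, where $\beta_{\mathsf c}=(-1/n)^{m_{\mathsf c}}$ and $|\alpha_{\mathsf c}|\le1$. If $m_{\mathsf c}=1$, then $\alpha_{\mathsf c}=1$.

A set of $j$ cells without conflicts is present with probability $(n-j)!/n!=\mathbb E(Z/n)^j$, where $n/Z$ has the Gamma law with shape $n+1$. A set with a conflict is never present. Expand the product and put $W=\max(Z,1/Z)$.

Inside the expectation over $Z$, each conflict-free cell factors out as $\alpha_{\mathsf c}Z/n+\beta_{\mathsf c}$. In absolute value this is at most $W\log W/n$ if $m_{\mathsf c}=1$, and at most $(1+1/n)W/n$ otherwise. The conflicting cells together contribute at most $(2W/n)^{N_2}$. So the left side is at most

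$$C\,2^{N_2}n^{-k}\,\mathbb E\big[W^k(\log W)^{N_1}\big].$$

With $s=\lceil\sqrt n\rceil$ we have $(\log W)^{N_1}\le N_1!\,s^{-N_1}W^s\le n^{-N_1/6}W^s$. For $j=k+s\le3\sqrt n$,

$$\mathbb EW^j\le\mathbb EZ^j+\mathbb EZ^{-j}=\prod_{i<j}(1-i/n)^{-1}+\prod_{i\le j}(1+i/n)\le C.\qquad∎$$

## 5. Green function representation

Let $\mathsf G$ be the diagonal matrix with entry $G_v$ at the vertices over $v$. For a finite multigraph $\mathcal J$ whose edges carry letters, define the weighted Bethe Hessian $H_{\mathcal J}$ by

$$
z^\top H_{\mathcal J}z=\sum_xz_x^2+\sum_{\text{edges }(e,x,y)}\frac{w_e^2(z_x^2+z_y^2)-2w_ez_xz_y}{1-w_e^2}.
$$

We write $H$ for this matrix when $\mathcal J$ is the whole lift. By (4.2),

$$a_e^2\zeta_eG_{o(e)}=\frac{w_e^2}{1-w_e^2},\qquad a_e\sqrt{G_{o(e)}G_{t(e)}}=\frac{w_e}{1-w_e^2}.$$

Together with (4.1), this gives

$$
\mathsf G^{1/2}(\lambda-A)\mathsf G^{1/2}=H. \tag{5.1}
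$$

If $\mathcal J$ is a finite subtree of $\mathbb T$ with vertex set $J$, the Schur complement of the attached branches gives in the same way

$$
\big[(\lambda-A_{\mathbb T})^{-1}\big]_{JJ}=\mathsf G^{1/2}H_{\mathcal J}^{-1}\mathsf G^{1/2}. \tag{5.2}
$$

Each edge term is at least $-\frac{|w_e|}{1+|w_e|}(z_x^2+z_y^2)$. Hence, by (4.3), for all $\lambda\in[\rho,L]$,

$$
H_{\mathcal J}\ge\tau/2\quad\text{if $\mathcal J$ has maximum degree at most two.} \tag{5.3}
$$

We now pass to non-backtracking walks. A *state* is a pair $(v,h)$, where $h$ is either $\varnothing$ or a forbidden letter with $o(h)=v$. For a family of vectors $U(v,h)\in\mathbb R^n$, and with $\xi_e=S_e-n^{-1}\mathbf 1\mathbf 1^\top$, put

$$
(BU)(v,h)=\sum_{o(e)=v,\ e\ne h}w_e\,\xi_e\,U(t(e),\bar e).
$$

Define also $(\iota f)(v,h)=f(v)$ and $(\pi U)(v)=U(v,\varnothing)$. The next lemma is a form of the weighted Ihara–Bass identity; compare [27, 1, 5, 25].

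**Lemma 5.1.** *Let $\lambda\in(\rho,L]$. If $I-B$ is invertible, then $\lambda$ is not a new eigenvalue, and*

$$\mathcal G(\lambda)=\mathsf G^{1/2}\big(\pi(I-B)^{-1}\iota-(I-\Pi)\big)\mathsf G^{1/2}.$$

*Proof.* Let $f\in\operatorname{Ran}\Pi$, $U=(I-B)^{-1}\iota f$ and $z=\pi U$. All values of $U=\iota f+BU$ have zero sum, so $\xi_e$ acts on them as $S_e$. Put $u_e=U(t(e),\bar e)$. Comparing the states $(o(e),\varnothing)$ and $(o(e),e)$ gives

$$z(o(e))-u_{\bar e}=w_eS_eu_e.$$

Combining this equation with the one for $\bar e$, we get

$$S_eu_e=\frac{S_ez(t(e))-w_ez(o(e))}{1-w_e^2}.$$

Therefore $f(v)=z(v)-\sum_{o(e)=v}w_eS_eu_e=(Hz)(v)$. Thus $H$ is invertible on $\operatorname{Ran}\Pi$, with inverse $\pi(I-B)^{-1}\iota$. Now use (5.1) and $B\iota(I-\Pi)=0$. ∎

**Lemma 5.2.** *Let $\lambda>\lambda_1$, and let $\Delta$ be a symmetric matrix supported on $J\times J$. Suppose that $\mathcal G(\lambda)_{JJ}$ is invertible. Then all eigenvalues of $\Pi(A+\Delta)\Pi$ on $\operatorname{Ran}\Pi$ are smaller than $\lambda$ if and only if*

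$$\big(\mathcal G(\lambda)_{JJ}\big)^{-1}-\Delta_{JJ}>0 .$$

*Proof.* The first property is equivalent to $\mathcal G^{1/2}\Delta\mathcal G^{1/2}<I$. This matrix has the same nonzero eigenvalues as $(\mathcal G_{JJ})^{1/2}\Delta_{JJ}(\mathcal G_{JJ})^{1/2}$. ∎

## 6. Proof of Theorems 2.1 and 2.2

We may assume that $\varepsilon$ and $\eta$ are small. Let $\Omega_\ell$ be the event that the lift has no cycle of length at most $\ell$. Loops and double edges count as cycles. The following is the main technical estimate.

**Proposition 6.1.** *For all $\varepsilon,\eta>0$ there is a fixed $\ell$ such that:*

*(i) $\mathbb P(\Omega_\ell,\ \lambda_1\ge\rho+n^{-2/3+\varepsilon})\to0$;*

*(ii) $\mathbb P(\Omega_\ell,\ (2.1)\text{ fails})\to0$, uniformly in $\lambda\in[\rho+n^{-2/3+\varepsilon},\rho+1]$.*

We first turn information about the trace into information about individual entries. Set $\lambda_*=\rho+n^{-2/3+\varepsilon}$.

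Let $X$ be a deterministic set of boundedly many vertices. For each fixed radius, the balls of that radius around the points of $X$ are disjoint trees with probability $1-O(1/n)$. Indeed, exploring them reveals boundedly many edges, and each leads to a previously seen vertex with probability $O(1/n)$. At each $x\in X$, select at most two incident edges by prescribing their letters. Let $\mathcal J$ be the graph formed by $X$ and these edges, and let $J$ be its vertex set.

**Lemma 6.2.** *Let $\mathcal F=\mathcal F_n$ be events invariant under relabelling within fibres. Suppose that, on $\mathcal F$, we have $\lambda_1<\lambda_*$ and $n^{-1}\operatorname{Tr}\mathcal G(\lambda_*)\le g(\rho)+o(1)$, with a deterministic error. Then*

$$\mathbf 1_{\mathcal F}\,\big\|\mathcal G(\lambda_*)_{JJ}-\mathsf G^{1/2}H_{\mathcal J}^{-1}\mathsf G^{1/2}\big\|\to0$$

*in probability, where $\mathsf G$ and $H_{\mathcal J}$ are evaluated at $\rho$.*

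*Proof.* Fix $\kappa>0$, and approximate $s\mapsto(\rho+\kappa-s)^{-1}$ uniformly on $[-L,\rho+\kappa/2]$ by a polynomial $P$. The entries of $P(A)\Pi$ and $P(A)$ differ by $O(1/n)$. When sufficiently large balls around $X$ are disjoint trees, the entries of $P(A)$ on $J$ agree with those computed on disjoint copies of $\mathbb T$.

By (5.2), it follows that on $\mathcal F$ the matrix $\mathcal G(\rho+\kappa)_{JJ}$ converges in probability to $\mathsf G^{1/2}H_{\mathcal J}^{-1}\mathsf G^{1/2}$ evaluated at $\rho+\kappa$. The same argument and bounded convergence give

$$\mathbb E\,\mathbf 1_{\mathcal F}\,\big|n^{-1}\operatorname{Tr}\mathcal G(\rho+\kappa)-g(\rho+\kappa)\big|\to0.$$

On $\mathcal F$, the matrix $D=\mathcal G(\lambda_*)-\mathcal G(\rho+\kappa)$ is positive semidefinite for large $n$. Following a prescribed letter is a bijection between fibres. So invariance under relabelling gives

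$$\mathbb E\,\mathbf 1_{\mathcal F}\|D_{JJ}\|\le\mathbb E\,\mathbf 1_{\mathcal F}\operatorname{Tr}D_{JJ}\le \frac{3|X|}{n}\,\mathbb E\,\mathbf 1_{\mathcal F}\operatorname{Tr}D\le 3|X|\big(g(\rho)-g(\rho+\kappa)\big)+o(1).$$

Let $\kappa\downarrow0$, and use Lemma 4.1 and (5.3). ∎

Next we insert the short cycles. Let $\mathcal C$ be a family of vertex-disjoint cycles that can occur in a lift. We *force* its cells one after another. To force $(e,x,y)$, replace the edges $(e,x,y')$ and $(e,x',y)$ by $(e,x,y)$ and $(e,x',y')$. Nothing is done if the cell is already present.

Each operation preserves the cells forced earlier, and it maps equally many lifts to each lift containing the new cell. So the resulting matrix $A^{\mathcal C}$ has the law of $A$ conditioned to contain $\mathcal C$.

**Lemma 6.3.** *Fix $\ell$, and let $\mathcal B=\mathcal B_n$ be a set of lifts. Suppose that for every fixed $M$,*

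$$\max_{\mathcal C}\mathbb P(\Omega_\ell,\ A^{\mathcal C}\in\mathcal B)\to0 .$$

*Here the maximum is over vertex-disjoint families of cycles of length at most $\ell$, with at most $M$ edges in total, including the empty family. Then $\mathbb P(A\in\mathcal B)\to0$.*

*Proof.* Any $m$ given cells are present with probability at most $(n-m)^{-m}$. Hence the expected number of edges on cycles of length at most $\ell$ is bounded by some $C_\ell$. Two such cycles that meet form a bounded subgraph with more edges than vertices, which occurs with probability $O(1/n)$. Outside an event of probability $C_\ell/M+o(1)$, the short cycles therefore form one of the families $\mathcal C$ above.

Suppose that the balls of radius $\ell+2$ around the vertices of $\mathcal C$ are disjoint trees in the unforced lift. Then every short cycle of the unforced lift avoids these vertices and survives the forcing. So if the short cycles of the forced lift are exactly $\mathcal C$, then $\Omega_\ell$ holds. For a family with $m$ edges, it follows that

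$$\mathbb P(A\in\mathcal B,\ \text{short cycles}=\mathcal C)\le (n-m)^{-m}\big(\mathbb P(\Omega_\ell,\ A^{\mathcal C}\in\mathcal B)+O(1/n)\big).$$

There are at most $C_Mn^m$ such families. Sum over them, and let $n\to\infty$ and then $M\to\infty$. ∎

**Proof of the upper bound in Theorem 2.1.** Choose $\ell$ by Proposition 6.1 with $\varepsilon/2$ in place of $\varepsilon$. Let $\mathcal F$ be the part of $\Omega_\ell$ on which $\lambda_1<\lambda_*$ and (2.1) holds at $\lambda_*$. Then $\mathbb P(\Omega_\ell\setminus\mathcal F)\to0$, and $\mathcal F$ satisfies the hypotheses of Lemma 6.2.

Fix a nonempty family $\mathcal C$ as in Lemma 6.3, and let $X$ be its vertex set. W.h.p. the balls of radius two around the points of $X$ are disjoint trees. Forcing then removes two edges at each $x\in X$, namely those carrying the two letters of $\mathcal C$ at $x$. These edges form a graph $\mathcal J$ as in Lemma 6.2.

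The inserted edges form a graph $\mathcal J'$ on the same vertex set $J$. It is the disjoint union of the cycles of $\mathcal C$ and of the single edges $x'y'$. In particular, it has maximum degree at most two.

Put $\Delta=A^{\mathcal C}-A$. It is supported on $J\times J$ and satisfies $\Delta=\Pi\Delta\Pi$. Applying (5.1) to both lifts gives $\mathsf G^{1/2}\Delta_{JJ}\mathsf G^{1/2}=H_{\mathcal J}-H_{\mathcal J'}$. With all coefficients evaluated at $\rho$, Lemma 6.2 shows that on $\mathcal F$, in probability,

$$
\mathsf G^{1/2}\Big(\big(\mathcal G(\lambda_*)_{JJ}\big)^{-1}-\Delta_{JJ}\Big)\mathsf G^{1/2}
\longrightarrow H_{\mathcal J}-(H_{\mathcal J}-H_{\mathcal J'})=H_{\mathcal J'} .
$$

The limit is at least $\tau/2$ by (5.3). So Lemma 5.2 gives

$$
\mathbb P\big(\Omega_\ell,\ \lambda_1(A^{\mathcal C})\ge\lambda_*\big)\to0 . \tag{6.1}
$$

For the empty family this is Proposition 6.1(i). For fixed $M$ there are boundedly many families up to relabelling, so (6.1) is uniform in $\mathcal C$. Lemma 6.3 gives $\lambda_1<\lambda_*$ w.h.p. ∎

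**Proof of Theorem 2.2.** Choose $\ell$ by Proposition 6.1 with $\varepsilon/4$ and $\eta/2$, and apply (6.1) with $\varepsilon/2$. On $\Omega_\ell$, outside an event of probability $o(1)$, the new eigenvalues of both $A$ and $A^{\mathcal C}$ are below $\rho+n^{-2/3+\varepsilon/2}$.

Their Green functions at $\lambda$ then have norm at most $2/(\lambda-\rho)$, and they differ by a matrix of rank at most $4M$. So their traces differ by at most $16M/(\lambda-\rho)$. Proposition 6.1(ii) and Lemma 6.3 conclude the proof. ∎

**Proof of the lower bound in Theorem 2.1.** For $s>0$, put

$$
\Phi(s)=\frac1n\operatorname{Tr}\big(\mathcal G(\rho+s)-\mathcal G(\rho+2s)\big)=\frac1n\sum_i\frac{s}{(\rho+s-\lambda_i)(\rho+2s-\lambda_i)} .
$$

Let $s_1=n^{-2/3+\varepsilon/2}$ and $s_2=n^{-2/3+\varepsilon}$. Lemma 4.1 gives $g(\rho+s)-g(\rho+2s)\asymp\sqrt s$. Theorem 2.2 with $\eta=\varepsilon/2$ then shows that w.h.p. $\Phi(s_j)\asymp\sqrt{s_j}$ for $j=1,2$. By the upper bound, also $\lambda_1\le\rho+s_1/2$ w.h.p.

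Suppose that $\lambda_k<\rho-s_2$. For $i\ge k$, the number $u=\rho-\lambda_i$ exceeds $s_2$, so $u^{-2}\le6(u+s_2)^{-1}(u+2s_2)^{-1}$. Treating the first $k-1$ terms separately, we obtain

$$
c\sqrt{s_1}\le\Phi(s_1)\le\frac{2k}{ns_1}+\frac{6s_1}{s_2}\Phi(s_2)\le\frac{2k}{ns_1}+\frac{Cs_1}{\sqrt{s_2}}=o(\sqrt{s_1}).
$$

This is impossible for large $n$. ∎

**Proof of Corollary 3.2.** By the two theorems, Lemma 6.2 applies with $\mathbb P(\mathcal F)\to1$ and $J=\{x\}$. Thus $\mathcal G(\lambda_*)_{xx}\to G_v(\rho)$ in probability. Its proof also gives $\mathcal G(\lambda)_{xx}\to G_v(\lambda)$ for each fixed $\lambda>\rho$. By Lemma 5.2, for $\lambda>\lambda_1$ we have $\mu<\lambda$ if and only if $d\,\mathcal G(\lambda)_{xx}<1$. Both claims follow, since $\mu\ge\lambda_1$ and $G_v$ is strictly decreasing. ∎

## Appendix A. Proof of Proposition 6.1

Fix $0<\eta\le\varepsilon/4$ and $\lambda\in[\rho+n^{-2/3+\varepsilon},L]$. Set

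$$\delta=c_0\sqrt{\lambda-\rho},\qquad K=\lceil\delta^{-1}\log^2n\rceil,\qquad p=\lfloor c_1\log n\rfloor .$$

The constant $c_1=c_1(\eta)$ is chosen in Lemma A.1. For large $n$,

$$
\frac{n^{\eta}}{n\delta^3}\le n^{-\varepsilon},\qquad T:=2(p+1)K\le\min\big(n^{1/3},\ \delta^{-1}\log^4n\big). \tag{A.1}
$$

All estimates below are uniform in $\lambda$.

### A.1. The approximate inverse

A *walk* is a sequence of cells $(e_i,x_{i-1},x_i)$, $1\le i\le k$, whose letters form a word. The cells need not be present in the lift. The value of the walk is $\prod_iw_{e_i}\xi_{(e_i,x_{i-1},x_i)}$. The entry of $B^k$ from $(x_0,h)$ to $(x_k,h')$ is the sum of the values of the walks with $e_1\ne h$ and $\bar e_k=h'$.

A walk is a *path* if $x_0,\dots,x_k$ are distinct. It is a *lasso* if $x_1,\dots,x_k$ are distinct and $x_0=x_m$ for some $1\le m\le k$. The first $m$ steps of a lasso form its *cycle*, the remaining steps form its *tail*, and $x_0$ is its *base*. The cells of a lasso are distinct, because $e_2\ne\bar e_1$.

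Let $Y_k$ and $R_k$ be the parts of $B^k$ that come from paths and from lassos, with $Y_0=I$. Prepending a step to a path produces either a path or a lasso, so $BY_{k-1}=Y_k+R_k$. With $Y=\sum_{k<K}Y_k$, this gives

$$
(I-B)Y=I-\sum_{k=1}^KR_k-Y_K . \tag{A.2}
$$

If the cycle $\gamma$ of a lasso has length at most $\ell$, then on $\Omega_\ell$ we have $\prod_{\mathsf c\in\gamma}(\xi_{\mathsf c}+1/n)=0$. Equivalently,

$$
\prod_{\mathsf c\in\gamma}\xi_{\mathsf c}=-\sum_{\varnothing\ne F\subset\gamma}n^{-|F|}\prod_{\mathsf c\in\gamma\setminus F}\xi_{\mathsf c}.
$$

Make this substitution in all such lassos, and let $R$ be the matrix obtained from $\sum_{k\le K}R_k$. We regard $R$ as defined for every lift.

The terms of $R$ are indexed by *links*. A link is a lasso with at most $K$ steps, together with a set $F$ of *ghost* steps on its cycle. The set $F$ is empty if the cycle is longer than $\ell$, and nonempty otherwise. Up to an overall sign, the value of a link is that of its lasso with $\xi$ replaced by $1/n$ on the ghost steps.

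Put $Q=Y\sum_{j<p}R^j$. By (A.2), on $\Omega_\ell$,

$$
(I-B)Q=I-\mathcal E,\qquad \mathcal E=R^p+Y_K\sum_{j<p}R^j . \tag{A.3}
$$

### A.2. Counting configurations

A *chain of order $j$* is a walk divided into a path of at most $K$ steps, possibly none, followed by $j$ links. The entries of $YR^j$, $R^j$ and $Y_K$ are sums of values of chains. Each chain contributes to at most $C$ entries.

A *configuration* consists of one or two chains of prescribed orders at most $p$. Its multigraph $\Gamma$ has the visited vertices as its vertices. It has one edge for each distinct cell used by a non-ghost step, and a separate edge for each ghost step. Let $\mu_{\mathsf e}$ be the number of steps that traverse an edge $\mathsf e$ of $\Gamma$. Let $m_*$ be the total number of steps, and put

$$\chi=|E(\Gamma)|-|V(\Gamma)|,\qquad \mathsf X=\sum_{\mathsf e}(\mu_{\mathsf e}-2)_+ .$$

By Lemma 4.2 and (A.1), the expectation of the product of the values of the chains is at most $C\mathfrak w$ in absolute value, where

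$$
\mathfrak w=2^{N_2}\,n^{-|E(\Gamma)|-N_1/6}\prod_{\text{steps}}|w_e| .
$$

Here $N_1$ and $N_2$ refer to the non-ghost cells. The weight $\mathfrak w$ is multiplicative over the components of $\Gamma$.

If $\Gamma$ is connected, then *at most $\chi+1$ links have ghost steps*. Indeed, deleting one ghost edge from each such link leaves $\Gamma$ connected, because the rest of the link's cycle joins the two endpoints.

**Lemma A.1.** *There is $c_1=c_1(\eta)>0$ such that the following holds for every fixed $\ell$ and all large $n$. Let $q\in\{1,2\}$ and $\chi\ge-1$. Consider the configurations for which $\Gamma$ is connected, has at least one edge and has excess $\chi$, and whose chains have at most $q$ distinct endpoints in total. Summing over them,*

$$
\sum\mathfrak w\,(1-\delta)^{-m_*}(1-\tau)^{-\mathsf X}\le n^{\eta(\chi+2)}\,\delta^{-2q}\,(n\delta^3)^{-\chi}.
$$

*Proof.* Call a vertex of $\Gamma$ *special* if it is an endpoint of a chain or has degree at least three. A chain never reverses its last letter. So every other vertex has degree two, its two edge ends carry different letters, and every chain that visits it passes straight through.

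Thus $\Gamma$ is a union of *segments* joining special vertices. The letters along a segment form a word, and $\mu_{\mathsf e}$ is constant on it. Only the first and last edges of a segment can be in conflict with another cell.

Let $\nu$ be the number of segments, so that there are $\nu-\chi$ special vertices. Counting degrees gives $2\nu\ge3(\nu-\chi)-2q$, that is,

$$\nu\le3\chi+2q. \tag{A.4}$$

We specify a configuration in four stages.

*The shape of $\Gamma$.* There are at most $4^\nu(2\nu)^\nu$ ways to group $2\nu$ half-edges consecutively into vertices and to pair them. The lengths of the segments sum to at most $T$, so they can be chosen in at most $\binom T\nu\le(3T/\nu)^\nu$ ways. By (A.4), the number of shapes is at most $(CT)^{3\chi+2q}$.

*The routes of the chains.* The cycle space of $\Gamma$ has $2^{\chi+1}$ elements. So $\Gamma$ has at most $2^{\chi+1}$ cycles, and at most $2^{\chi+1}$ paths between two given vertices.

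Choose the endpoints of the chains in at most $(\nu+1)^4$ ways, and describe each chain backwards. Suppose that the final vertex of a link is known. Its base is either this vertex, if the tail is empty, or a vertex of degree at least three. So the base, the oriented cycle and the tail can be chosen in at most $2(\nu+2)4^{\chi+1}$ ways. The base is the final vertex of the preceding piece. The initial path has at most $2^{\chi+1}$ routes.

By (A.4), there are therefore at most $C_2^{(\chi+2)(2p+6)}$ routes, where $C_2$ is an absolute constant. We choose $c_1$ so that $C_2^{2p+6}\le n^{\eta/2}$ for large $n$. The ghost steps can be chosen in at most $2^{\ell(\chi+1)}$ ways.

*The letters.* We sum over the word on each segment separately. Consider a segment of length $m$ that is traversed $\mu\ge2$ times. By (4.3), it contributes at most

$$
\sum_{e_1\to\dots\to e_m}\prod_{i=1}^m\frac{|w_{e_i}|^\mu}{(1-\delta)^\mu(1-\tau)^{\mu-2}}\le\sum_{e_1\to\dots\to e_m}\prod_{i=1}^m\frac{w_{e_i}^2}{(1-\delta)^2}\le C .
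$$

A segment that is traversed once and has $\gamma$ ghost edges contains at least $(m-2-\gamma)_+$ cells counted by $N_1$. It contributes at most

$$|\vec E|^m\,n^{-(m-2-\gamma)_+/6}\le|\vec E|^{2+\gamma}.$$

There are at most $\ell(\chi+1)$ ghost edges, and $N_2\le2\nu$. So this stage contributes at most $C_\ell^{\chi+2}$, including the factor $2^{N_2}$.

*The vertices.* The letters determine the fibres. The vertices can therefore be chosen in at most $n^{|V(\Gamma)|}$ ways. Together with the factor $n^{-|E(\Gamma)|}$, this gives $n^{-\chi}$.

Multiply the four bounds and use $T\le\delta^{-1}\log^4n$. The constants and logarithms amount to at most $(C_\ell\log^{12}n)^{\chi+2}$, which is below $n^{\eta(\chi+2)/2}$ for large $n$. ∎

### A.3. Completion of the proof

By (A.1), the bounds in Lemma A.1 decrease geometrically in $\chi$, with ratio at most $n^{-\varepsilon}$.

*Norms.* The expected squared Frobenius norm of a sum of chains is a sum over pairs of chains with common endpoints. Here $\Gamma$ is connected and we take $q=2$. Pairs of chains with no steps contribute $O(n)$. Lemma A.1 gives, for $j\le p$,

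$$
\mathbb E\|YR^j\|_F^2+\mathbb E\|R^j\|_F^2\le n^2,\qquad \mathbb E\|Y_K\|_F^2\le n^2(1-\delta)^{2K}\le n^2\exp(-2\log^2n). \tag{A.5}
$$

*The power $R^p$.* In $\mathbb E\|R^p\|_F^2$ we have $\chi\ge0$. Let $\chi_0=\lceil45/\varepsilon\rceil$. The terms with $\chi>\chi_0$ sum to at most $n^{2-\varepsilon\chi_0}\le n^{-43}$.

Suppose that $\chi\le\chi_0$. Of the $2p$ links, at least $2p-\chi_0-1\ge p$ have no ghost step, and so have cycles longer than $\ell$. The graph $\Gamma$ has at most $2^{\chi_0+1}$ cycles. Hence one cycle of length greater than $\ell$ is used by at least $p2^{-\chi_0-1}$ links, and

$$\mathsf X\ge\ell\,(p2^{-\chi_0-1}-2)\ge\ell p\,2^{-\chi_0-2}.$$

By Lemma A.1, these terms sum to at most $n^2(1-\tau)^{\ell p2^{-\chi_0-2}}$. The constant $c_1$ does not depend on $\ell$, so we can now fix $\ell$ large enough that this is at most $n^{-43}$.

Together with (A.5) and the Cauchy–Schwarz inequality, we obtain

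$$\mathbb E\|\mathcal E\|\le n^{-20},\qquad\mathbb E\|Q\|^2\le n^3 .$$

By Markov's inequality, $\|\mathcal E\|\le n^{-10}$ and $\|Q\|\le n^6$ outside an event of probability $2n^{-9}$. When these bounds and $\Omega_\ell$ hold, (A.3) shows that $I-B$ is invertible, with

$$
\|(I-B)^{-1}\|\le2n^6,\qquad\|(I-B)^{-1}-Q\|\le2n^{-4}. \tag{A.6}
$$

*Proof of (i).* By Lemma 5.1 and (A.6), $\|\mathcal G(\lambda)\|\le Cn^6$. So no new eigenvalue lies within $n^{-7}$ of $\lambda$. Take a union bound over a grid of spacing $n^{-7}$ in $[\rho+n^{-2/3+\varepsilon},L]$. Since $\|A\|\le L$, this proves (i), with exceptional probability $O(n^{-2})$.

*Proof of (ii).* A closed path has no steps, so $\operatorname{Tr}(\mathsf G\pi Y\iota)=ng(\lambda)$. Lemma 5.1 and (A.6) give

$$
\operatorname{Tr}\mathcal G(\lambda)=ng(\lambda)+\sum_{j=1}^{p-1}\operatorname{Tr}(\mathsf G\pi YR^j\iota)+O(1).
$$

The second moment of the $j$th summand is a sum over pairs of closed chains. Each chain contains a link, so every component of $\Gamma$ has excess at least zero. If $\Gamma$ is connected, apply Lemma A.1 with $q=2$. Otherwise, apply it with $q=1$ to each of the two components. This yields

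$$\mathbb E\big|\operatorname{Tr}(\mathsf G\pi YR^j\iota)\big|^2\le Cn^{4\eta}\delta^{-4}.$$

Recall that $\delta^2=c_0^2(\lambda-\rho)$ and $p\le c_1\log n$. Markov's inequality now proves (ii) with $3\eta$ in place of $\eta$. Since $\eta$ was arbitrary, the proposition follows. ∎
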